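\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ev}{\Omega^{\mathrm{ev}}}
\newcommand{\oc}{\mathring{c}}
\DeclareMathOperator{\Eq}{Eq}
\newtheorem{Theorem}{Theorem}
\newtheorem*{TheoremOne}{Theorem \ref{thm:High}}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Example}[Lemma]{Example}

\begin{document}
\begin{frontmatter}
\title{Bordism of Pseudomanifolds with Strata of Even Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Goresky--MacPherson bordism groups of oriented PL pseudomanifolds with strata of even codimension are determined in every dimension other than six. They vanish in odd dimensions, and they are $\Z$, $(\Z/2)^{(\infty)}$ and $\Z^{(\infty)}\oplus(\Z/2)^{(\infty)}$ in dimensions $0$, $2$ and $4$. In every even dimension from eight on, the group is the direct sum of countably many copies of every recursively presented abelian group. The proof extracts bordism invariants from the monodromy along two-dimensional intrinsic strata, computes their target for fibre products of free groups, and realizes these fibre products by moving $3$-spheres inside five-dimensional links.
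\end{abstract}

\begin{keyword}
Bordism \sep Pseudomanifolds \sep Intrinsic stratification \sep Cutting and pasting \sep Recursively presented groups
\MSC[2020] 57Q20 \sep 57N80 \sep 55N33 \sep 20F10 \sep 20J05
\end{keyword}
\end{frontmatter}

\section{Introduction}\label{sec:Intro}

Since the work of Thom \cite{Thom}, one of the first questions about any class of geometric cycles has been to compute its bordism groups. Intersection homology was introduced together with such a class. Goresky and MacPherson \cite[\S5]{GM} defined a signature for oriented pseudomanifolds which can be stratified with strata of even codimension only. They proved its invariance under bordisms of the same kind. We call these spaces \emph{even} and write $\Ev_n$ for their bordism groups. Compact complex varieties of pure dimension are examples.

Bordism groups have been computed for several other classes of singular spaces: Euler spaces by Akin \cite{AkinSW}, Witt spaces by Siegel \cite{Siegel}, intersection homology Poincar\'e spaces by Pardon \cite{Pardon}, and classes carrying Wu numbers by Goresky and Pardon \cite{GP}. Friedman \cite{FriedmanBordism} gives a general framework based on intrinsic stratifications. In these computations one modifies a cycle until it satisfies a homological condition which makes its cone an admissible bordism.

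That method is not available for the original class, because the cone on a space of even dimension has a vertex of odd codimension. Coning does show that $\Ev_n=0$ for odd $n$, and Siegel's plumbing examples show that $\Ev_{4j}$ maps onto the Witt group of $\Q$ for $j>0$. To our knowledge the groups themselves have not been determined. We determine them for all $n\neq6$. The main case is the following.

\begin{TheoremOne}
For every even $n\geq8$, the group $\Ev_n$ is isomorphic to the direct sum of countably many copies of every recursively presented abelian group.
\end{TheoremOne}

The group $\Ev_n$ is itself recursively presented, so the task is to split an arbitrary recursively presented abelian group off it. There are three steps.
\begin{enumerate}[(a)]
\item The points of an even $n$-space with a given link of dimension $n-3$ form a punctured surface. In an even bordism they form the complement of a $1$-manifold in a $3$-manifold. If the monodromy of the link lies in a suitable group $\Gamma$, one obtains a bordism invariant in $H_2(\Gamma)$ modulo classes of tori.
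\item If $\Gamma$ is a fibre product of free groups over a torsion-free group $\Lambda$, this quotient is $H_3(\Lambda)$. We find $\Lambda$ inside the fundamental group of a $5$-manifold with $\pi_2=0$, such that $H_3(\Lambda)$ has a prescribed summand.
\item We build a link whose monodromy always lies in $\Gamma$, together with a family of such links which realizes all of $\Gamma$.
\end{enumerate}

The construction needs links of dimension at least five, and we do not obtain the isomorphism type of $\Ev_6$. Corollary~\ref{cor:Six} records what we prove there. As in \cite{GM}, pseudomanifolds are not assumed to be normal, and our examples use this freedom.

Several of the ideas have antecedents elsewhere. Second homology modulo tori appears in the cutting and pasting groups of \cite{KKNO,Neumann}. Fibre products of free groups go back to Mihailova \cite{Mihailova}, and their second homology was studied by Baumslag and Roseblade \cite{BR}. Baumslag, Dyer and Miller \cite{BDM} realized all recursively presented abelian groups as third homology groups of finitely presented groups. Lemma~\ref{lemma:Subgroup} is the variant of their theorem which our geometry requires.

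\section{Definitions and Statement of Results}\label{sec:Defs}

Homology has integer coefficients unless indicated, and $A^{(\infty)}$ is the direct sum of countably many copies of $A$. We write $cL$, $\oc L$ and $\Sigma L$ for the cone, the open cone and the suspension.

\begin{Definition}
An \emph{$n$-pseudomanifold} is a locally compact polyhedron in which every simplex is a face of an $n$-simplex, and every $(n-1)$-simplex is a face of exactly two. It is \emph{closed} if it is compact. It is \emph{even} if it admits a PL stratification, in the sense of \cite{GM}, all of whose strata have even codimension.

An \emph{even bordism} is a compact polyhedron $W$ with a collared closed pseudomanifold $\partial W\subset W$, such that $W-\partial W$ is an even pseudomanifold. The group $\Ev_n$ consists of the closed oriented even $n$-pseudomanifolds modulo oriented even bordism, with disjoint union as addition.
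\end{Definition}

\begin{Definition}\label{def:U}
A group is \emph{recursively presented} if it has a presentation with recursively enumerable sets of generators and relations. Let $A_0,A_1,\dots$ be the groups given by an effective list of all such presentations of abelian groups, and put
\[ U:=\bigoplus_i A_i^{(\infty)}. \]
Then $U$ is recursively presented, and $U\oplus A\cong U$ for every recursively presented abelian group $A$.
\end{Definition}

\begin{Theorem}\label{thm:High}
For every even $n\geq8$ there is an isomorphism $\Ev_n\cong U$.
\end{Theorem}

\begin{Theorem}\label{thm:Low}
We have $\Ev_n=0$ for odd $n$, and
\[ \Ev_0\cong\Z,\qquad \Ev_2\cong(\Z/2)^{(\infty)},\qquad
\Ev_4\cong\Z^{(\infty)}\oplus(\Z/2)^{(\infty)}. \]
\end{Theorem}

\begin{Example}
Both $\Q$ and $\Q/\Z$ are direct summands of $\Ev_8$. Hence there are even $8$-spaces of every finite order. There is also one of infinite order which, for each $m\geq1$, is bordant to $m$ disjoint copies of another. By comparison, Witt bordism in dimension eight is $\Z\oplus(\Z/2)^{(\infty)}\oplus(\Z/4)^{(\infty)}$ \cite{Siegel}.
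\end{Example}

The invariant used for Theorem~\ref{thm:Low} also gives the following.

\begin{Corollary}\label{cor:Six}
For every even $n\geq6$, the group $\Ev_n$ has a direct summand $\Z^{(\infty)}$, and no algorithm decides whether a triangulated closed oriented even $n$-space bounds.
\end{Corollary}

General facts about even spaces are collected in \S\ref{sec:Strata}. They lead to Theorem~\ref{thm:Low} and the corollary in \S\ref{sec:Low}. The group theory is done in \S\ref{sec:Groups} and the links are built in \S\ref{sec:Links}. Theorem~\ref{thm:High} is proved in \S\ref{sec:Splitting}. The appendix supplies PL structures for the families we use.

\section{Intrinsic Strata of Even Spaces}\label{sec:Strata}

We use the following facts about an $n$-pseudomanifold $X$; see \cite{AkinManifold,Morton} and \cite[\S2.10]{FriedmanBook}.
\begin{enumerate}
\item[(P1)] The polyhedral link of $x\in X$ is PL homeomorphic to a join $S^{d-1}*L$, where $L$ is not a suspension. The number $d=d(x)$ and the PL type of $L$ are unique. We call $L$ the \emph{intrinsic link}. Thus $x$ has a neighbourhood $\R^d\times\oc L$.
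\item[(P2)] The points with $d(x)=d$ form a PL $d$-manifold, the \emph{intrinsic $d$-stratum}. These strata form a PL stratification. It is refined by every PL stratification and by every triangulation.
\end{enumerate}
By (P1), the intrinsic strata of $X\times\R$ are the products of those of $X$ with $\R$. So the intrinsic strata of a bordism are products near the boundary.

\begin{Lemma}\label{lemma:Criterion}
For a triangulated pseudomanifold $X$ the following are equivalent:
\begin{enumerate}[(i)]
\item $X$ is even;
\item all non-empty intrinsic strata have even codimension;
\item the link of every simplex of odd codimension is PL homeomorphic to a suspension.
\end{enumerate}
\end{Lemma}

\begin{proof}
A non-empty intrinsic $d$-stratum contains a $d$-dimensional piece of any refinement. With (P2) this shows that (i) and (ii) are equivalent. A point in an open simplex $\sigma$ has $d(x)=\dim\sigma$ exactly when the link of $\sigma$ is not a suspension. This gives the equivalence with (iii).
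\end{proof}

In particular evenness is a local condition, it passes to collared boundaries, and even bordisms can be glued.

\begin{Lemma}\label{lemma:Recursive}
The group $\Ev_n$ is recursively presented.
\end{Lemma}

\begin{proof}
PL homeomorphism of finite complexes, with or without orientations, is a recursively enumerable relation, since it is generated by stellar moves. By Lemma~\ref{lemma:Criterion}(iii) we can therefore enumerate the triangulated closed oriented even $n$-spaces. We can likewise enumerate the oriented even bordisms triangulated with a simplicial collar. Take the former as generators. As relations, identify orientation-preservingly homeomorphic generators, equate disjoint union with addition, and set the boundaries of the latter equal to zero.
\end{proof}

\begin{Lemma}\label{lemma:Cones}
Every closed oriented even space of odd dimension bounds. If $n$ is even, the following hold in $\Ev_n$.
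\begin{enumerate}[(i)]
\item The mapping torus of an orientation-preserving PL automorphism of a closed even $(n-1)$-space represents zero.
\item Cutting a space along a closed bicollared hypersurface and regluing by an orientation-preserving PL homeomorphism does not change its class.
\item If $X_1,X_2,X_3$ are oriented even $n$-dimensional bordisms with a common boundary, then $[X_1\cup-X_3]=[X_1\cup-X_2]+[X_2\cup-X_3]$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $Z$ is even and of odd dimension, then $cZ$ is an even bordism. The mapping torus of $h\colon Z\to Z$ bounds that of $ch\colon cZ\to cZ$. For manifolds, (iii) is standard, and the change in (ii) is bordant to a mapping torus \cite[Ch.~1]{KKNO}. The bordisms used there are locally products of the given pieces or hypersurfaces with intervals. The same constructions therefore give even bordisms.
\end{proof}

\begin{Definition}
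For even $n>0$, let $P_n$ be the abelian group generated by the oriented PL types of closed even $(n-1)$-spaces which are not suspensions, subject to $[-L]=-[L]$. It is a direct sum of copies of $\Z$ and $\Z/2$. For a closed oriented even $n$-space $X$, let $\nu(X)\in P_n$ be the sum of the links of the points of its intrinsic $0$-stratum.
\end{Definition}

\begin{Lemma}\label{lemma:Points}
This defines a homomorphism $\nu\colon\Ev_n\to P_n$. Every class in its kernel has a representative with empty intrinsic $0$-stratum.
\end{Lemma}

\begin{proof}
An even bordism of dimension $n+1$ has no interior $0$-stratum. Its $1$-stratum is thus a compact $1$-manifold. The arcs of this manifold pair off the points of the $0$-stratum of the boundary, and paired points have links $L$ and $-L$.

Conversely, suppose that $\nu(X)=0$. Then the points of the $0$-stratum can be paired in this way. For each pair attach $cL\times[0,1]$ to $X\times[0,1]$, along cone neighbourhoods of the two points in $X\times\{1\}$. The other end of the resulting even bordism has no $0$-stratum.
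\end{proof}

Now let $n\geq4$ be even, and let $L$ be a closed $(n-3)$-pseudomanifold which is not a suspension. Let $Z$ be a closed even $n$-space or an even bordism of dimension $n+1$, and put $d=2$ or $d=3$ accordingly. We write $N_L(Z)$ for the set of points whose intrinsic link is $L$, disregarding orientations. At boundary points the link is taken in $\partial Z$.

\begin{Lemma}\label{lemma:Surface}
The space $N_L(Z)$ is the complement of a proper, locally flat, compact submanifold of codimension two in a compact PL $d$-manifold $\bar N_L(Z)$. Moreover $\partial\bar N_L(Z)=\bar N_L(\partial Z)$.
\end{Lemma}

\begin{proof}
The set $N_L(Z)$ is open and closed in the $d$-stratum. By evenness its frontier lies in the $(d-2)$-stratum, which is compact. Near an interior point of the latter, $Z$ has the form $\R^{d-2}\times\oc L'$. Here $L'$ is even and of odd dimension, so its $1$-stratum consists of circles. In this chart
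\[ N_L(Z)=\R^{d-2}\times(0,1)\times\kappa, \]
where $\kappa$ is a union of some of these circles. Hence the normalization of the closure of $N_L(Z)$ is locally a disjoint union of copies of $\R^{d-2}\times\oc S^1$. Take this normalization as $\bar N_L(Z)$. Near the boundary the construction is a product.
\end{proof}

\section{Low Dimensions}\label{sec:Low}

We use M\"ullner's theorem \cite{Mullner}: in every dimension $k\geq3$ there is a closed connected oriented smooth manifold $J^k$ which admits no self-map of degree $-1$.

For a non-empty closed oriented even space $L$ of odd dimension $k$, put
\begin{equation}\label{eq:Y}
Y(L):=\Sigma L\vee S^{k+1},
\end{equation}
with the sphere attached at the south pole. This is a closed even space. We orient it so that the north pole has link $L$. The south pole then has link $-(L\sqcup S^k)$.

\begin{proof}[Proof of Corollary \ref{cor:Six}]
Let $L_j$ be the disjoint union of $J^{n-1}$ and $j$ spheres. The classes $[L_j]$ generate distinct infinite cyclic summands of $P_n$, and $\nu(Y(L_j))=[L_j]-[L_{j+1}]$. So $\Ev_n$ maps onto a free abelian group of infinite rank, which splits off. This argument also applies for $n=4$.

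Let $M$ be a closed connected oriented PL $(n-1)$-manifold. If $M$ is not a PL sphere, then it is not a suspension, and $[M]$ occurs with non-zero coefficient in $\nu(Y(M))$. Hence $Y(M)\sqcup-Y(S^{n-1})$ bounds exactly when $M$ is a PL sphere. For $n-1\geq5$ this is undecidable by a theorem of S.~P.~Novikov \cite{VKF}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Low}]
Odd $n$ is covered by Lemma~\ref{lemma:Cones}. Even spaces of dimension at most one are manifolds, so $\Ev_0=\Z$.

\emph{Case $n=2$.} The generators of $P_2$ are the unions of $r\geq2$ circles, and each has order two. A $2$-sphere with $r$ points identified realizes the $r$th generator. By Lemma~\ref{lemma:Points} the kernel of $\nu$ is represented by oriented surfaces, and these bound.

\emph{Case $n=4$.} For $r\geq2$ let $L$ consist of $r$ circles, and let $\chi_r(X)$ be the Euler characteristic of $\bar N_L(X)$ modulo two. It is a bordism invariant by Lemma~\ref{lemma:Surface}. With $\sigma$ the signature of \cite{GM}, we claim that
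\[ (\sigma,\nu,(\chi_r)_r)\colon\ \Ev_4\longrightarrow\Z\oplus P_4\oplus(\Z/2)^{(\infty)} \]
is injective.

Let $[X]$ be in the kernel. We may assume that $X$ has no $0$-stratum. Its singular set is then a closed surface $N$. Its normalization is a closed oriented $4$-manifold $M$, in which the preimage of $N$ is a locally flat surface $\tilde N$. The map $\tilde N\to N$ is a finite covering.

Let $\xi$ be the normal plane bundle of $\tilde N$. Form $X_\xi$ from the sphere bundle $S(\xi\oplus\R)$ by collapsing its zero section along $\tilde N\to N$. Lemma~\ref{lemma:Cones}(iii) gives $[X]=[M]+[X_\xi]$.

Remove a disc from each component of $N$. Over the preimage of the remainder, $\xi$ is isomorphic to $\xi_0=\R\oplus\det T\tilde N$, because $w_1(\xi)=w_1(\tilde N)$. After reflecting the summand $\R$ on some components, the isomorphism preserves the orientations of the total spaces. So $X_\xi$ and $X_{\xi_0}$ differ by cutting and regluing over the boundaries of the discs, and they have the same class.

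The construction of $X_{\xi_0}$ also applies to coverings of $3$-manifolds. For each $r$ it thus defines a homomorphism
\[ \Z/2\oplus H_2(\mathfrak S_r;\Z/2)\ \cong\ \mathfrak N_2(B\mathfrak S_r)\longrightarrow\Ev_4 . \]
Here $\mathfrak N_2$ is unoriented bordism, $\mathfrak S_r$ is the symmetric group, and the first summand records the Euler characteristic.

The mod $2$ cohomology of $\mathfrak S_r$ is detected on elementary abelian $2$-subgroups \cite[\S3]{Quillen}. The second mod $2$ homology of such a subgroup is spanned by tori and Klein bottles. Hence every class with even Euler characteristic is a sum of coverings of tori and Klein bottles. For these, $X_{\xi_0}$ is a mapping torus and bounds. All $\chi_r(X)$ vanish, so $[X]=[M]$. Then $M$ has signature zero and bounds, which proves the claim.

It follows that $\Ev_4$ is the direct sum of a countable free abelian group and a countable vector space over $\Z/2$. The free part has infinite rank by the proof of Corollary~\ref{cor:Six}. The trivial $r$-fold coverings of $\R P^2$ give elements of order two, and the $\chi_r$ show that they are independent.
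\end{proof}

\section{Second Homology Modulo Tori}\label{sec:Groups}

For a space $B$, let $\bar H_2(B)$ be the quotient of $H_2(B)$ by the classes of all maps $S^1\times S^1\to B$. For a group, we apply this to its classifying space.

A subgroup of a finitely presented group is \emph{recursively enumerable} if the set of words representing its elements is. Higman's theorem \cite{Higman} says that a recursively presented group embeds in a finitely presented group. The images of the generators can be computed, so the image is a recursively enumerable subgroup.

\begin{Lemma}\label{lemma:Subgroup}
Let $A$ be a recursively presented abelian group. There are a closed connected oriented smooth $5$-manifold $K$ and a subgroup $\Lambda$ of $\Pi=\pi_1K$ such that:
\begin{enumerate}[(i)]
\item $\pi_2K=0$, and $\Pi$ is torsion-free, has trivial centre and is not free;
\item $\Lambda$ is recursively enumerable and equal to its normalizer in $\Pi$;
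\item $A$ is a direct summand of $H_3(\Lambda)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Embed $A$ in $Q_0=\langle x_1,\dots,x_a\mid r_1,\dots,r_b\rangle$. Let $\hat C$ be the covering of the presentation complex which has fundamental group $A$. In its cellular chain complex put $D=C_1(\hat C)/\partial C_2(\hat C)$. Then $A=H_1(\hat C)$ is a direct summand of $D$, since the quotient embeds in the free abelian group $C_0(\hat C)$.

We next transpose the presentation. Write the Fox derivative $\partial r_i/\partial x_j$ as a sum of terms $\epsilon u$, with $\epsilon=\pm1$ and $u$ a word. Let $v_j$ be the product, over all $i$ and all these terms, of the words $u^{-1}z_i^{\epsilon}u$. Let $E$ be the presentation complex of
\[ \langle x_1,\dots,x_a,z_1,\dots,z_b\mid v_1,\dots,v_a\rangle. \]
Its fundamental group maps onto $Q_0$ by $z_i\mapsto1$. Let $\hat E$ be the covering which belongs to the preimage of $A$.

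The $2$-cells of $\hat E$ correspond to the edges of $\hat C$. The lifts of the $z_i$ are loops, and they correspond to the $2$-cells of $\hat C$. By construction the coboundary of such a loop is the boundary of the corresponding $2$-cell. The lifts of the $x_j$ have coboundary zero, because each path $u^{-1}$ is retraced. Hence compactly supported cohomology is given by $H^2_c(\hat E)\cong D$.

Let $M$ be the boundary of a regular neighbourhood $V$ of $E$ in $\R^6$. Then $\pi_1M=\pi_1E$. For the corresponding coverings we have $H_3(\hat V)=H_4(\hat V)=0$, so Poincar\'e--Lefschetz duality gives
\[ H_3(\hat M)\cong H_4(\hat V,\hat M)\cong H^2_c(\hat E)\cong D. \]

By Gromov's hyperbolization \cite{DJ}, there is a map $M'\to M$ of degree one from a closed connected oriented aspherical PL manifold. In dimension five we may smooth $M'$. The map is onto on fundamental groups. Let $\Lambda_0\subset\pi_1M'$ be the preimage of $A$. The induced map $\hat M'\to\hat M$ is proper and has degree one, so it is split surjective on homology. Thus $D$ is a direct summand of $H_3(\hat M')=H_3(\Lambda_0)$.

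Finally put
\[ K=M'\,\#\,(S^1\times S^4),\qquad \Pi=\pi_1M'*\langle z\rangle,\qquad \Lambda=\Lambda_0*\langle z\rangle. \]
Then (i) and (iii) hold, and $\Lambda$ is recursively enumerable. Suppose that $g$ normalizes $\Lambda$. By normal forms in the free product, the element $gzg^{-1}\in\Lambda$ is conjugate to $z$ within $\Lambda$. The centralizer of $z$ is $\langle z\rangle$, so $g\in\Lambda$.
\end{proof}

Fix these data, and a surjection $\iota\colon F\to\Pi$ from a free group of finite rank at least three. Put $R_0=\ker\iota$ and $R=\iota^{-1}(\Lambda)$. For two homomorphisms $\varphi,\varphi'$ from $F$ to one group, write
\[ \Eq(\varphi,\varphi')=\{(f,f')\in F\times F:\varphi(f)=\varphi'(f')\}. \]
We need three subgroups of $F\times F$:
\[ \Gamma_1=\Eq(\iota,\iota),\qquad \Gamma_2=\{(r,r):r\in R\},\qquad \Gamma=\Gamma_1\cap(R\times R). \]

\begin{Lemma}\label{lemma:Fibre}
These groups have the following properties.
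\begin{enumerate}[(i)]
\item $\Gamma_1$ and $\Gamma_2$ are equal to their normalizers in $F\times F$.
\item $\Gamma_2=\Eq(\varphi,\varphi')$ for two homomorphisms $\varphi,\varphi'\colon F\to\pi_1K'$, where $K'$ is a closed connected oriented smooth $5$-manifold.
\item $\bar H_2(\Gamma)\cong H_3(\Lambda)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (i): If $(f,f')$ normalizes $\Gamma_1$, then $\iota(f^{-1}f')$ is central in $\Pi$, hence trivial. If $(f,f')$ normalizes $\Gamma_2$, then $f$ normalizes $R$, so $f\in R$. Also $f^{-1}f'$ centralizes the non-trivial normal subgroup $R_0$ of $F$, so $f=f'$.

Part (ii): The amalgamated product $F*_RF$ is recursively presented. Embed it in a finitely presented group, and realize that group as $\pi_1K'$. Let $\varphi$ and $\varphi'$ be the inclusions of the two factors.

Part (iii): The first projection presents $\Gamma$ as an extension of the free group $R$ by the free group $R_0$. Its spectral sequence gives $H_2(\Gamma)=H_1(R;R_0^{\mathrm{ab}})$. In the same way $H_2(R_0\times R_0)=H_1(R_0;R_0^{\mathrm{ab}})$. The five-term sequence of $R_0\to R\to\Lambda$ now identifies the cokernel of $H_2(R_0\times R_0)\to H_2(\Gamma)$ with $H_1(\Lambda;R_0^{\mathrm{ab}})$. This is $H_3(\Lambda)$, by the exact sequence
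\[ 0\to R_0^{\mathrm{ab}}\to\textstyle\bigoplus\Z\Lambda\to\Z\Lambda\to\Z\to0. \]

The group $H_2(R_0\times R_0)$ is generated by tori, so it remains to see that there are no further torus classes. A homomorphism $\Z^2\to\Gamma$ takes values in a subgroup $\langle a\rangle\times\langle b\rangle$ of $F\times F$. If it is not injective, it factors through $\Z$ and gives the zero class. If it is injective, its image contains $(a^m,1)$ and $(1,b^m)$ for some $m>0$. Then $\iota(a)$ and $\iota(b)$ have finite order and are trivial. So the image lies in $R_0\times R_0$.
\end{proof}

\section{Links with Prescribed Monodromy}\label{sec:Links}

Let $G$ be a wedge of circles with $\pi_1G=F$. Let $B\to G\times G$ be the covering which belongs to $\Gamma$, with components $p_1,p_2\colon B\to G$. It is a locally finite aspherical $2$-complex. We shall construct a family of links over $B$ from which the universal covering of $B$ can be recovered.

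Choose a basis $y_1,y_2,\dots$ of $F$. Let $w_1,\dots,w_m$ list the elements $y_i$, the products $y_iy_j$ for $i<j$, and $y_1y_2y_3$. The next argument is a standard one about groups acting on trees; compare \cite{CM}.

\begin{Lemma}\label{lemma:Rigid}
An automorphism $\alpha$ of $F$ which sends each $w_l$ to a conjugate of $w_l^{\pm1}$ is inner.
\end{Lemma}

\begin{proof}
In the Cayley tree all edges of the axis of $\alpha(y_i)$ have label $y_i$. So two such axes share no edge. The translation length of $\alpha(y_i)\alpha(y_j)$ is therefore $2$ plus twice the distance between the axes. By hypothesis this length is $2$. Thus the axes meet pairwise, and being subtrees they have a common vertex.

After a conjugation this vertex is the identity, and $\alpha(y_i)=y_i^{\epsilon_i}$. The condition on $y_iy_j$ makes all signs equal. They are positive, because $y_1^{-1}y_2^{-1}y_3^{-1}$ is not conjugate to $(y_1y_2y_3)^{\pm1}$.
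\end{proof}

\begin{Definition}\label{def:Marked}
Let $T$ be a connected sum of copies of $S^1\times S^2$ with $\pi_1T=F$. Embed $G$ in $T$, inducing the identity of $F$. In $T-G$ choose disjoint \emph{marked circles} representing $w_1,\dots,w_m$.

Using a framing of $T$, choose small coordinate balls which are centred at the points $x\in G$, depend continuously on $x$, and avoid the marked circles. Let $c_x$ be the unit circle of $\R^2\times0$ in the ball at $x$.

Since $c_x$ is connected and null-homotopic, it can serve as a base point. An isomorphism $\pi_1(T,c_x)\to F$ is \emph{admissible} if it sends the $l$th marked circle to the conjugacy class of $w_l^{\pm1}$, for each $l$.
\end{Definition}

By Lemma~\ref{lemma:Rigid}, $F$ acts freely and transitively by conjugation on the admissible isomorphisms. As $x$ varies, they form the universal covering of $G$. The next lemma couples the circles $c_x$ in two copies of $T$.

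\begin{Lemma}\label{lemma:Ties}
Let $M$ be a closed connected oriented smooth $5$-manifold, and let $\psi,\psi'\colon F\to\pi_1M$ be homomorphisms. Let $C$ be a connected locally finite complex with based PL maps $p,p'\colon C\to G$ such that $\psi p_*=\psi'p'_*$. Assume that $\dim C=1$, or that $\dim C=2$ and $\pi_2M=0$.

Then $M$ contains disjoint copies $T,T'$ of $T$ and a locally trivial family of oriented embedded $3$-spheres $\tau_b$, $b\in C$, such that:
\begin{enumerate}[(i)]
\item $\tau_b$ meets $T$ and $T'$ transversely, exactly in $c_{p(b)}$ and $c_{p'(b)}$;
\item at the base point of $C$, the inclusions of $T$ and $T'$ induce $\psi$ and $\psi'$, when $\pi_1M$ is based along $\tau_b$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Embed two disjoint copies of $G$ in $M$ which induce $\psi$ and $\psi'$ with respect to a path joining their vertices. They have disjoint regular neighbourhoods $V,V'$ of the form $V_0\times[-1,1]$, where $V_0$ is a boundary connected sum of copies of $S^1\times D^3$. Realize $T$ in $V_0\times\{0\}$ as a parallel copy of $\partial V_0$. Its normal bundle has a framing whose last vector is vertical.

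With the coordinate ball at $x\in G\subset T$ we obtain coordinates $\R^3\times\R^2$ in which $T=\R^3\times0$. Let $\sigma_x$ be the unit sphere of $(\R^2\times0)\times\R^2$. It meets $T$ transversely in $c_x$. The vertical segment from the top of $\sigma_x$ to $V_0\times\{1\}$ misses $T$. Call its end point $a(x)$. Define $\sigma'_x$ and $a'(x)$ in $V'$ in the same way.

Let $M^\circ$ be the closure of $M-(V\cup V')$. Its inclusion in $M$ is an isomorphism on $\pi_1$ and $\pi_2$. The maps $ap,a'p'\colon C\to M^\circ$ induce the same homomorphism with respect to the chosen path. Under either hypothesis on $C$ they are homotopic. This gives a family of paths from $a(p(b))$ to $a'(p'(b))$.

Double points in a family of arcs over a $2$-complex have expected dimension $2+1+1-5<0$. By general position we may thus take all the paths to be neatly embedded arcs. Extend them by the vertical segments.

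Near their ends these arcs have a unit normal field which is also normal to the small spheres, namely the third coordinate direction of $\R^3$. It extends along the whole family, because $C\times[0,1]$ has dimension at most three and $S^3$ is $2$-connected. Its orthogonal complement in the normal bundle has rank three. The boundary of a thin disc bundle in this complement is a tube $S^2\times[0,1]$.

Let $\tau_b$ be the connected sum of $\sigma_{p(b)}$ and $\sigma'_{p'(b)}$ along this tube, oriented by the first summand. Local triviality follows from isotopy extension; see Lemma~\ref{lemma:Semialgebraic}.
\end{proof}

We apply the lemma twice. First take $M=K$, $\psi=\psi'=\iota$ and $C=B$, with the maps $p_1,p_2$. This gives $T_1,T_2\subset K$ and spheres $\tau_b$.

Then take $M=K'$ with the homomorphisms of Lemma~\ref{lemma:Fibre}(ii), and let $p=p'$ be the covering of $G$ which belongs to $R$. The map $p_1$ lifts to this covering. Pulling back gives $T_1,T_3\subset K'$ and spheres $\tau'_b$ for $b\in B$. Both $\tau_b$ and $\tau'_b$ meet $T_1$ in $c_{p_1(b)}$.

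\begin{Definition}\label{def:Link}
Glue $K$ and $K'$ along $T_1$. Call the following submanifolds \emph{distinguished}: the three manifolds $T_i$, all their marked circles, and the spheres $\tau_b,\tau'_b$. List them as $Z_1,Z_2,\dots$. For each $j$ attach $2^{j+1}$ copies of $Z_j\times S^{5-\dim Z_j}$ along $Z_j\times\{\mathrm{pt}\}$. Call the result $L^0_b$.

For odd $k\geq5$ put
\[ L_b=J^k\sqcup\bigl(L^0_b\times S^{k-5}\bigr), \]
omitting the sphere factor if $k=5$. Orient all the constituent manifolds, continuously in $b$. Let $L$ be the fibre over the base point of $B$.
\end{Definition}

The space $L^0_b$ is stratified with strata of dimensions $1$, $3$ and $5$. So the $L_b$ form a locally trivial family of closed oriented even $k$-spaces. They are disconnected, hence not suspensions. Put $n=k+3$.

\begin{Lemma}\label{lemma:Monodromy}
Let $Z$ be a closed oriented even $n$-space or an oriented even bordism of dimension $n+1$. Then $N_L(Z)$ carries a canonical orientation and a canonical principal $\Gamma$-bundle. Both are compatible with passage to the boundary.
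\end{Lemma}

\begin{proof}
Choose a chart $\R^d\times\oc L$ at an interior point of $N_L(Z)$, and let
\[ O=\R^d\times(0,1)\times L \]
be the complement of $N_L(Z)$ in it. We use the names $J,K,K',Z_j$ also for the corresponding subsets of $O$. The factor $S^{k-5}$ is simply connected when present, so their fundamental groups are unchanged.

We first show that these subsets do not depend on the product structure. Call the closure of a component of the regular part of $O$ a \emph{sheet}. A point lies in $Z_j$ exactly when $2^{j+1}$ occurs in the binary expansion of the number of sheets through it. Then $K$ is the only sheet containing $T_1\cup T_2$, and $K'$ is the only one containing $T_1\cup T_3$. Finally, $J$ is the only sheet which meets no other.

Hence an inclusion of charts preserves all these subsets and their intersections. It is a homotopy equivalence on each, because the product neighbourhoods of a point of $N_L(Z)$ in the two charts are mutually cofinal.

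\emph{The orientation.} Orient $\R^d$ so that $\R^d\times(0,1)\times J$ has the orientation induced by $Z$. The local degree of a change of charts on $\R^d\times\oc J$ is the product of its degree on $\R^d$ and the degree of the induced self-equivalence of $J$. To see this, cap with the generator of $H^{k+1}$ of the sheet closure relative to the complement of $\R^d$; that group is $H^k(J)$. The degree on $J$ is $+1$ by the choice of $J$. So the orientation is well defined.

\emph{The bundle.} The connected sets
\[ c_1=T_1\cap\tau=T_1\cap\tau',\qquad c_2=T_2\cap\tau,\qquad c_3=T_3\cap\tau' \]
serve as base points in the $T_i$. The simply connected sets $\tau$ and $\tau'$ serve as base points in $K$ and $K'$. Inclusions give homomorphisms $i_1,i_2$ from $\pi_1T_1,\pi_1T_2$ to $\pi_1K$, and $i'_1,i'_3$ from $\pi_1T_1,\pi_1T_3$ to $\pi_1K'$.

Let $\mathcal T(O)$ be the set of triples of admissible isomorphisms $\alpha_j\colon\pi_1T_j\to F$ such that
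\[ \Eq(i_1\alpha_1^{-1},i_2\alpha_2^{-1})=\Gamma_1,\qquad
\Eq(i'_1\alpha_1^{-1},i'_3\alpha_3^{-1})=\Gamma_2. \]
This set is non-empty by Lemma~\ref{lemma:Ties}(ii).

The group $F^3$ acts freely and transitively on all admissible triples. An element $(f_1,f_2,f_3)$ conjugates the two equalizers by $(f_1,f_2)$ and $(f_1,f_3)$. By Lemma~\ref{lemma:Fibre}(i), it takes a given member of $\mathcal T(O)$ into $\mathcal T(O)$ exactly when $(f_1,f_2)\in\Gamma_1$ and $(f_1,f_3)\in\Gamma_2$. This says that $(f_1,f_2)\in\Gamma$ and $f_3=f_1$.

So $\mathcal T(O)$ is a $\Gamma$-torsor. Inclusions of charts induce equivariant bijections, compatibly with composition, and these define the bundle. Compatibility with the boundary follows by using product charts in a collar.
\end{proof}

Let $N$ be a compact oriented PL manifold of dimension two or three, and let $f\colon N\to B$ be a PL map. Let $X(N,f)$ be the total space of the bundle over $N$ whose fibre at $x$ is the space $Y(L_{f(x)})$ of \eqref{eq:Y}. By Lemma~\ref{lemma:Semialgebraic} it is a closed oriented even space or an oriented even bordism, with boundary $X(\partial N,f)$.

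\begin{Lemma}\label{lemma:Realization}
This construction defines a homomorphism $\theta\colon\bar H_2(B)\to\Ev_n$. If $N$ is a closed surface, then $N_L(X(N,f))$ is $N$ with its given orientation, and its canonical $\Gamma$-bundle is classified by $f$.
\end{Lemma}

\begin{proof}
The oriented bordism group of surfaces over $B$ is $H_2(B)$. So we obtain a homomorphism $H_2(B)\to\Ev_n$. If $N$ is a torus, then $X(N,f)$ fibres over a circle, and the fibrewise cone of Lemma~\ref{lemma:Cones}(i) is a null-bordism. This gives $\theta$.

The north pole section has intrinsic link $L$. The south pole section has intrinsic link $L\sqcup S^k$, which has one more component. All other points lie in intrinsic strata of dimension greater than two. Hence $N_L(X(N,f))$ is the north pole section. Its orientation is that of $N$, by the convention for $Y(L)$.

The torsors $\mathcal T$ can be formed for the spaces $L_b$ themselves. They give a principal $\Gamma$-bundle over $B$, whose pullback under $f$ is the canonical bundle. By the observation after Definition~\ref{def:Marked}, a loop $(f_1,f_2)\in\Gamma=\pi_1B$ moves the standard admissible triple by $(f_1,f_2,f_1)$. So this bundle is the universal covering of $B$.
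\end{proof}

\section{Splitting the Bordism Groups}\label{sec:Splitting}

We now construct a left inverse of $\theta$. The surface $N_L(X)$ may have punctures with non-trivial monodromy, so we need a consistent way to close them.

No non-trivial element of a free group is conjugate to its inverse, and so the same holds in $\Gamma\subset F\times F$. For every pair $\{\gamma,\gamma^{-1}\}$ of non-trivial conjugacy classes of $\Gamma$, attach one disc to $B$ along a loop representing $\gamma$. Call the result $B^+$. The map $H_2(B)\to H_2(B^+)$ is injective with free cokernel. So the projection $H_2(B)\to\bar H_2(B)$ extends to a homomorphism
\[ u\colon H_2(B^+)\longrightarrow\bar H_2(B), \]
which we fix.

\begin{Definition}
Let $S$ be a compact oriented surface with a map $f\colon S\to B$. Cap off every null-homotopic boundary circle by a disc in $B$. Cap off every other boundary circle by a homotopy in $B$ to one of the attaching loops or its reverse, followed by the attached disc. Let $\langle S,f\rangle\in\bar H_2(B)$ be the value of $u$ on the resulting closed surface.
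\end{Definition}

\begin{Lemma}\label{lemma:Caps}
The element $\langle S,f\rangle$ does not depend on the caps. It is invariant under homotopy of $f$ and additive under gluing along boundary circles. It vanishes if $S$ is an annulus or a torus. For closed $S$ it is the class of $f_*[S]$.
\end{Lemma}

\begin{proof}
An essential boundary circle determines the attached disc. It also determines the orientation in which that disc is used, since no non-trivial class equals its inverse. Two caps therefore differ by a torus in $B$. Two caps of an inessential circle differ by a sphere in the aspherical space $B$. This proves independence and homotopy invariance.

When two circles are glued, we can use the same cap for both, with opposite orientations. This gives additivity. For an annulus, cap one end by the reversed annulus followed by the reversed cap of the other end; the resulting class is zero. The remaining claims follow from the definition of $u$.
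\end{proof}

\begin{Lemma}\label{lemma:Split}
The homomorphism $\theta$ has a left inverse $\Phi\colon\Ev_n\to\bar H_2(B)$.
\end{Lemma}

\begin{proof}
Let $X$ be a closed oriented even $n$-space. By Lemmas~\ref{lemma:Surface} and~\ref{lemma:Monodromy}, the space $N_L(X)$ is a closed oriented surface with finitely many punctures, and its $\Gamma$-bundle has a classifying map $f$ to $B$. Let $S(X)$ be the complement of small open discs about the punctures, and put
\[ \Phi(X)=\langle S(X),f\rangle. \]
This is additive under disjoint union and changes sign with the orientation.

Suppose that $X=\partial W$. Then $N_L(W)$ is the complement of finitely many proper arcs and circles in the compact oriented $3$-manifold $\bar N_L(W)$. Remove an open tubular neighbourhood of them. The result is a compact oriented $3$-manifold, and the canonical bundle gives a map from it to $B$ which extends $f$. Its boundary therefore represents zero in $H_2(B)$.

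This boundary consists of $S(X)$, one annulus for each arc, and one torus for each circle. Lemma~\ref{lemma:Caps} gives $\Phi(X)=0$. So $\Phi$ is defined on $\Ev_n$, and $\Phi\theta=\mathrm{id}$ by Lemma~\ref{lemma:Realization}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:High}]
Carry out \S\ref{sec:Groups} with $A=U$, and \S\ref{sec:Links} with $k=n-3$. By Lemmas~\ref{lemma:Subgroup} and~\ref{lemma:Fibre}, $U$ is a direct summand of $\bar H_2(B)\cong H_3(\Lambda)$. By Lemma~\ref{lemma:Split} we can write $\Ev_n\cong U\oplus C$ for some group $C$. Since $U\cong U\oplus U$, we get
\[ \Ev_n\ \cong\ U\oplus U\oplus C\ \cong\ U\oplus\Ev_n\ \cong\ U. \]
The last isomorphism holds by Lemma~\ref{lemma:Recursive} and Definition~\ref{def:U}.
\end{proof}

\appendix
\section{PL Structures on the Families}
\renewcommand{\thesection}{A}

The fibrewise suspension of a PL bundle is not PL in the obvious coordinates. We avoid this difficulty by working semialgebraically, and use three standard facts.
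\begin{enumerate}
\item[(S1)] Compact semialgebraic sets can be triangulated compatibly with finitely many semialgebraic subsets. Compact polyhedra which are semialgebraically homeomorphic are PL homeomorphic \cite{SY}.
\item[(S2)] Up to semialgebraic homeomorphism, the link of a point depends only on the semialgebraic germ at that point \cite{CK}.
\item[(S3)] For finite $r$, compact smooth manifolds have semialgebraic $C^r$ models. Relative approximation, tubular neighbourhoods and cut-off functions are available in this category \cite{Shiota}.
\end{enumerate}

\begin{Lemma}\label{lemma:Semialgebraic}
The families of Lemma~\ref{lemma:Ties}, and hence the family $L_b$, can be chosen semialgebraic over each finite subcomplex and semialgebraically locally trivial. Each $X(N,f)$ is then a closed even space or, after attaching an outer collar, an even bordism. Its intrinsic links are those of $N\times Y(L)$.
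\end{Lemma}

\begin{proof}
The conditions on the arcs and normal fields in Lemma~\ref{lemma:Ties} are open, once these are prescribed near the ends. By (S3) we may choose the coordinate balls, arcs, fields and tube radii cell by cell, so that they are semialgebraic and depend continuously on the parameter in the $C^r$ topology, for large $r$.

Let $b$ be close to $b_0$. Cutting off the difference of the coordinate maps gives diffeomorphisms of $T$ and $T'$ which carry the coordinate balls at $b_0$ to those at $b$ and fix the marked circles. Extend them to $M$ using the normal framings and a cut-off. On $T_1$ we use the same diffeomorphism for $K$ and for $K'$.

After this correction, $\tau_b$ and $\tau_{b_0}$ agree near $T\cup T'$. Elsewhere $\tau_b$ is the graph of a small section in a tubular neighbourhood of $\tau_{b_0}$. A cut-off translation by this section completes the trivialization. All these maps are semialgebraic and continuous in $b$.

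The trivializations extend over the attached products of Definition~\ref{def:Link}, and then over suspensions and wedges. So $X(N,f)$ is a compact semialgebraic set which is locally semialgebraically homeomorphic to $N\times Y(L)$. This remains true when $N$ is extended by an outer collar. By (S1) and (S2), the two spaces have the same PL links at corresponding interior points. Lemma~\ref{lemma:Criterion} now gives evenness. The same argument applies to the fibrewise cone used in Lemma~\ref{lemma:Realization}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Thom} R.~Thom, Quelques propri\'et\'es globales des vari\'et\'es diff\'erentiables, Comment. Math. Helv. 28 (1954) 17--86.
\bibitem{GM} M.~Goresky, R.~MacPherson, Intersection homology theory, Topology 19 (1980) 135--162.
\bibitem{AkinSW} E.~Akin, Stiefel--Whitney homology classes and bordism, Trans. Amer. Math. Soc. 205 (1975) 341--359.
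\bibitem{Siegel} P.~H.~Siegel, Witt spaces: a geometric cycle theory for $KO$-homology at odd primes, Amer. J. Math. 105 (1983) 1067--1105.
\bibitem{Pardon} W.~Pardon, Intersection homology Poincar\'e spaces and the characteristic variety theorem, Comment. Math. Helv. 65 (1990) 198--233.
\bibitem{GP} M.~Goresky, W.~Pardon, Wu numbers of singular spaces, Topology 28 (1989) 325--367.
\bibitem{FriedmanBordism} G.~Friedman, Stratified and unstratified bordism of pseudomanifolds, Topology Appl. 194 (2015) 51--92.
\bibitem{KKNO} U.~Karras, M.~Kreck, W.~D.~Neumann, E.~Ossa, Cutting and Pasting of Manifolds; SK-Groups, Publish or Perish, Boston, 1973.
\bibitem{Neumann} W.~D.~Neumann, Manifold cutting and pasting groups, Topology 14 (1975) 237--244.
\bibitem{Mihailova} K.~A.~Mihailova, The occurrence problem for direct products of groups, Dokl. Akad. Nauk SSSR 119 (1958) 1103--1105.
\bibitem{BR} G.~Baumslag, J.~E.~Roseblade, Subgroups of direct products of free groups, J. London Math. Soc. (2) 30 (1984) 44--52.
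\bibitem{BDM} G.~Baumslag, E.~Dyer, C.~F.~Miller III, On the integral homology of finitely presented groups, Topology 22 (1983) 27--46.
\bibitem{AkinManifold} E.~Akin, Manifold phenomena in the theory of polyhedra, Trans. Amer. Math. Soc. 143 (1969) 413--473.
\bibitem{Morton} H.~R.~Morton, Joins of polyhedra, Topology 9 (1970) 243--249.
\bibitem{FriedmanBook} G.~Friedman, Singular Intersection Homology, Cambridge University Press, 2020.
\bibitem{Mullner} D.~M\"ullner, Orientation reversal of manifolds, Algebr. Geom. Topol. 9 (2009) 2361--2390.
\bibitem{VKF} I.~A.~Volodin, V.~E.~Kuznetsov, A.~T.~Fomenko, The problem of discriminating algorithmically the standard three-dimensional sphere, Russian Math. Surveys 29:5 (1974) 71--172.
\bibitem{Quillen} D.~Quillen, The Adams conjecture, Topology 10 (1971) 67--80.
\bibitem{Higman} G.~Higman, Subgroups of finitely presented groups, Proc. Roy. Soc. London Ser. A 262 (1961) 455--475.
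\bibitem{DJ} M.~W.~Davis, T.~Januszkiewicz, Hyperbolization of polyhedra, J. Differential Geom. 34 (1991) 347--388.
\bibitem{CM} M.~Culler, J.~W.~Morgan, Group actions on $\R$-trees, Proc. London Math. Soc. (3) 55 (1987) 571--604.
\bibitem{SY} M.~Shiota, M.~Yokoi, Triangulations of subanalytic sets and locally subanalytic manifolds, Trans. Amer. Math. Soc. 286 (1984) 727--750.
\bibitem{CK} M.~Coste, K.~Kurdyka, On the link of a stratum in a real algebraic set, Topology 31 (1992) 323--336.
\bibitem{Shiota} M.~Shiota, Nash Manifolds, Lecture Notes in Math. 1269, Springer, 1987.
\end{thebibliography}
\end{document}
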